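\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cl}[theorem]{Claim}
\newenvironment{pf}{\noindent{\bf Proof: }}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{cl}}
\newcommand{\desc}{\operatorname{Desc}}
\newcommand{\sse}{\subseteq}

\title{On Arborescences with Degree Bounds:\\
Within One of Optimal, and Within Two in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest possible maximum degree of a spanning tree can be determined to within one, by a classical result of
F\"urer and Raghavachari. For spanning arborescences in digraphs, the best known error has been two since 2008, and it
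was obtained by iterative relaxation. We determine the optimal error in the directed case, and show that error two
needs no linear programming at all.
\begin{itemize}
\item Our main result is that whenever the natural LP relaxation is feasible, some arborescence exceeds each
  out-degree bound by at most {\em one}. Hence the optimal maximum out-degree can be estimated to within one in
  polynomial time, which is best possible unless P${}={}$NP. The theorem holds under a weaker Hall-type condition, and
  extends to an arbitrary matroid constraint on the arcs. We do not obtain a polynomial time algorithm that constructs
  this arborescence.

\item We construct an arborescence that exceeds each bound by at most {\em two} in deterministic time $m^{1+o(1)}$,
  using one depth-first search and one maximum flow. The same guarantee and running time hold for strongly connected
  spanning subgraphs and for undirected spanning trees.

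\item Bang-Jensen, Thomass\'e and Yeo conjectured that every $k$-arc-strong digraph has an arborescence with
  out-degrees at most $d^+(v)/k+1$. We disprove this for every $k\ge 3$, and prove the bound
  $\lceil d^+(v)/k\rceil+1$ for every $k$.
\end{itemize}
\end{abstract}

\section{Introduction}

In degree-bounded network design one looks for a subgraph that has a prescribed connectivity and uses few edges at each
vertex. Meeting the degree bounds exactly is NP-hard already for spanning trees, because this includes the Hamiltonian
path problem. The best one can hope for is therefore to exceed each bound by one. For undirected spanning trees this was
achieved by F\"urer and Raghavachari~\cite{FR94}, and then by Singh and Lau~\cite{SL07} in the presence of costs.

The basic directed problem is {\em degree-bounded arborescence}. Given a digraph, a root, and a bound $b_v$ for each
vertex $v$, it asks for a spanning tree directed away from the root in which every $v$ has at most $b_v$ children.
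Local search has only given logarithmic additive errors here~\cite{KKRR04,DZ17}. The strongest known result is due to
Bansal, Khandekar and Nagarajan~\cite{BKN08}, who used iterative relaxation to obtain out-degrees at most $b_v+2$.

Bansal, Khandekar, K\"onemann, Nagarajan and Peis~\cite{BK+10} later extended iterative relaxation to {\em crossing}
constraints, which bound the number of chosen elements in more general sets. They treat spanning trees,
contra-polymatroid intersection and a class of lattice polyhedra. Arborescences escape their intersection theorem, as
they point out in the corrected version of their paper. In this paper we show that the right additive error for
arborescences is one, and we give a crossing version of this result. We also match the algorithmic guarantee
of~\cite{BKN08} in almost-linear time.

\medskip
\noindent {\bf Notation.} Throughout, $D=(V,E)$ is a loopless digraph with $n\ge2$ vertices and $m$ arcs; parallel arcs
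are allowed. Every vertex is assumed to be reachable from the root $r$. An {\em arborescence} is spanning, and is rooted
at $r$ unless stated otherwise. We write $\delta^-(S)$ for the arcs entering $S\sse V$, $\delta^+(v)$ for the arcs
leaving $v$, and $d^+(v)=|\delta^+(v)|$. Degree bounds $b_v$ are non-negative integers, and $b(X)=\sum_{v\in X}b_v$.

For $A\sse E$, let $t(A)$ be the number of distinct tails of arcs in $A$. A non-empty set $S\sse V\setminus\{r\}$ is
{\em guarded} by $A$ if $\delta^-(S)\sse A$. Let $\nu(A)$ be the maximum number of pairwise disjoint sets guarded by $A$.
For a vertex set $X$, we abbreviate $\nu(X):=\nu(\bigcup_{v\in X}\delta^+(v))$.

\subsection{Results, Techniques and Outline}

\paragraph{Additive Error One.}
Call $x\in\mathbb{R}_+^E$ a {\em fractional arborescence} if $x(\delta^-(S))\ge1$ for every non-empty
$S\sse V\setminus\{r\}$. The natural LP relaxation asks for a fractional arborescence with $x(\delta^+(v))\le b_v$ for
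all $v$. Disjoint sets are entered by disjoint sets of arcs, so every fractional arborescence satisfies
\begin{equation}\label{eq:weak}
\nu(A)\le x(A)\qquad\forall A\sse E.
\end{equation}
In particular, if the LP is feasible then the following condition holds, with one unit to spare:
$$(*)\qquad \nu(X)\le b(X)+1\qquad\forall X\sse V.$$
Our main result, proved in Section~\ref{sec:one}, is the following.

\begin{theorem}\label{thm:one}
If $(*)$ holds, and in particular if the natural LP relaxation is feasible, then $D$ has an arborescence in which every
vertex $v$ has out-degree at most $b_v+1$.
\end{theorem}

Both constants are tight. A star with $b_r+2$ leaves shows that $(*)$ cannot be relaxed to $b(X)+2$, and
Section~\ref{sec:gap} gives feasible LPs for which some bound must be exceeded. Let $\Delta^*$ denote the smallest
maximum out-degree of an arborescence. Deciding whether $\Delta^*=1$ is NP-hard, so the next statement is optimal
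unless P${}={}$NP.

\begin{corollary}\label{cor:estimate}
One can compute in polynomial time an integer $\beta$ with $\beta\le\Delta^*\le\beta+1$.
\end{corollary}

The difficulty in digraphs is that relieving one overloaded vertex may require a whole path of new arcs. Every vertex
on this path may be full and need relief of its own, and these operations interfere with each other. We install such a
path one arc at a time, starting from the root. When the path reaches a full vertex, we freeze the installed part and
start a new path. The point is that every frozen part ends at a full vertex. As a result, a set $X$ of full vertices
containing these endpoints is the tail set of at most $|X|-1$ frozen arcs, however long the paths are. One extra unit
per vertex pays for these arcs.

We stress that this procedure terminates by a lexicographic argument, and that we have no polynomial bound on its
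running time. Corollary~\ref{cor:estimate} concerns the optimal {\em value}. Whether the arborescence of
Theorem~\ref{thm:one} can be found in polynomial time remains open.

\paragraph{Crossing Arborescence.}
The argument does not need the constraints to be separate for different vertices. It applies to any matroid on the
arcs.

\begin{theorem}\label{thm:matroid}
Let $N$ be a matroid on $E$ with $\rk_N(A)\ge\nu(A)-1$ for all $A\sse E$. Then $D$ has an arborescence that becomes
independent in $N$ after deleting at most one outgoing arc at each vertex. The hypothesis holds whenever the
independence polytope of $N$ contains a fractional arborescence.
\end{theorem}

For example, let $\{E_i\}$ be a laminar family of arc sets with integer bounds $b_i$. If some fractional arborescence has
$x(E_i)\le b_i$ for all $i$, then some arborescence has at most $b_i+t(E_i)$ arcs in each $E_i$. We show in
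Section~\ref{sec:gap} that an error of $t(E_i)-1$ can be unavoidable.

\paragraph{An Almost-Linear Time Algorithm.}
With one more unit of error, the problem reduces to a single maximum flow. The following is proved in
Section~\ref{sec:fast}.

\begin{theorem}\label{thm:fast}
There is a deterministic $m^{1+o(1)}$ time algorithm that returns either a set $X$ violating $(*)$, or a spanning
subgraph $H$ that contains an arborescence and has out-degree at most $b_v+2$ at every $v$. If $D$ is strongly
connected, then so is $H$.
\end{theorem}

\begin{corollary}\label{cor:fast}
Each of the following can be found in deterministic time $m^{1+o(1)}$:
\begin{enumerate}
\item an arborescence of maximum out-degree at most $\Delta^*+2$;
\item in a strongly connected digraph, a strongly connected spanning subgraph whose maximum out-degree is within two of
  optimal;
\item in a connected undirected graph, a spanning tree whose maximum degree is within two of optimal.
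\end{enumerate}
\end{corollary}

The algorithm spends one arc per vertex on a depth-first search forest of the {\em reversed} digraph. Once these arcs are
present, all the connectivity constraints follow from $n-1$ of them, which form a laminar family. These are met by a
bipartite assignment, at the price of the second unit.

\paragraph{Highly Connected Digraphs.}
A digraph is {\em $k$-arc-strong} if every non-empty proper vertex set is entered by at least $k$ arcs. Bang-Jensen,
Thomass\'e and Yeo~\cite{BTY03} conjectured that such a digraph has an arborescence with out-degrees at most
$d^+(v)/k+1$, and proved this for $k=2$. The result of~\cite{BKN08} gives $\lceil d^+(v)/k\rceil+2$. In
Section~\ref{sec:gap} we show that the conjecture holds after rounding up, and fails without it.

\begin{theorem}\label{thm:strong}
Every $k$-arc-strong digraph has, for each choice of root, an arborescence with out-degrees at most
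$\lceil d^+(v)/k\rceil+1$. For every $k\ge3$ there is a $k$-arc-strong digraph in which no arborescence, with any root,
has all out-degrees at most $d^+(v)/k+1$.
\end{theorem}

\subsection{Related Work}

Klein, Krishnan, Raghavachari and Ravi~\cite{KKRR04} found arborescences of out-degree $O(\Delta^*+\log n)$ in
quasi-polynomial time. Duan and Zhang~\cite{DZ17} obtained $(1+\epsilon)\Delta^*+O(\log n)$ by a combinatorial polynomial
time algorithm, for each fixed $\epsilon>0$. To our knowledge, the LP-based algorithm of~\cite{BKN08} was the only one
achieving $\Delta^*+2$, and no combinatorial algorithm with constant additive error was known.

With arc costs, Lau et al.~\cite{LNSS07} obtained twice the optimal cost with out-degrees $2b_v+2$. It was shown
in~\cite{BKN08} that the natural LP cannot give both a constant cost factor and a constant additive error. Our results
accordingly do not involve costs.

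For undirected graphs, Win~\cite{Win89} proved that a connected graph has a spanning tree of maximum degree at most $k$
if deleting any set $X$ leaves at most $(k-2)|X|+2$ components. Theorem~\ref{thm:one} is a directed counterpart of this
theorem. Fast algorithms that lose a factor $1+\epsilon$ as well as an additive term appear in~\cite{DHZ20,CQT21}.
The running time needed for error one was recently improved in~\cite{BFW26,BFSW26}. The undirected part of
Corollary~\ref{cor:fast} has error two, and so does not subsume these results.

Our proofs use several earlier ideas. Counting the subtrees that hang from high-degree vertices goes back
to~\cite{FR94,KKRR04}. The lexicographic search is modeled on the alternating trees of Haxell~\cite{Hax95}. Stating the
hypothesis as a rank condition on the flats of a matroid follows Aharoni and Berger~\cite{AB06}. The laminar family in
Section~\ref{sec:fast} is the loop nesting forest of Tarjan~\cite{Tar76}.

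\section{Crossing Arborescence with Matroid Constraints}
\label{sec:one}

In this section we prove Theorems~\ref{thm:one} and~\ref{thm:matroid}. We write $\rk$ and $\spn$ for the rank and
closure in a matroid $M$. A {\em cyclic flat} is a closed set that is a union of circuits. Note that the closure of any
union of circuits is a cyclic flat. Both theorems follow from the next lemma.

\begin{lemma}\label{lem:key}
Let $M$ be a matroid on $E$ such that every non-empty cyclic flat $A$ satisfies
\begin{equation}\label{eq:rank}
\rk(A)\ge\nu(A)+t(A)-1.
\end{equation}
Then $D$ has an arborescence that is independent in $M$.
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:key}}

Suppose, for a contradiction, that every arborescence is dependent. We define a finite set of states, and show that
each state can be improved.

Let $T$ be an arborescence, and let $Q_1,\ldots,Q_k$ be simple directed paths starting at $r$, none of them contained in
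$T$. Write $Q_i=P_iR_i$, where $P_i$ is the longest initial segment of $Q_i$ that lies in $T$, and let $g_i$ be the
first arc of $R_i$. We say that $Q_i$ is {\em blocked} if $g_i\in\spn(T)$. Define subsets
$J_0\sse J_1\sse\cdots\sse J_k$ of $T$ by
\begin{align*}
J_0&:=\{e\in T\mid e\text{ lies in a circuit contained in }T\},\\
J_i&:=J_{i-1}\cup\{e\in T\mid e\text{ lies in a circuit contained in }T+g_i\}.
\end{align*}
If $Q_i$ is blocked, then $g_i$ lies in a circuit of $T+g_i$, and hence $g_i\in\spn(J_i)$.

\begin{definition}\label{def:state}
A {\em state} is a tuple $(T;Q_1,\ldots,Q_k)$ as above, with $k\ge0$, in which $T$ has maximum rank among all
arborescences and the following hold for each $i\in\{1,\ldots,k\}$.
\begin{enumerate}
\item[(a)] The arc of $T$ entering the last vertex of $Q_i$ belongs to $J_{i-1}$.
\item[(b)] No arc of $R_i$ belongs to $\spn(J_{i-1})$.
\item[(c)] No head of an arc of $R_i$ lies on $P_1,\ldots,P_{i-1}$.
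\item[(d)] If $i<k$, then $Q_i$ is blocked.
\end{enumerate}
The {\em signature} of the state is $(s_1,\ldots,s_k,\infty)$, where $s_i=2|R_i|$ if $Q_i$ is blocked and
$s_i=2|R_i|-1$ otherwise. Here $|R_i|$ is the number of arcs of $R_i$.
\end{definition}

States with $k=0$ exist. For each blocked path we have $g_i\in\spn(J_i)\setminus\spn(J_{i-1})$, so
$\rk(J_i)>\rk(J_{i-1})$. Thus $k\le n$, and there are finitely many states. The next two claims show that no state has a
lexicographically smallest signature, which is the desired contradiction.

\begin{cl}\label{cl:extend}
If all of $Q_1,\ldots,Q_k$ are blocked (possibly $k=0$), then there is a path $Q_{k+1}$ such that
$(T;Q_1,\ldots,Q_{k+1})$ is a state. Its signature is smaller.
\end{cl}

\begin{pf}
Let $J:=J_k$ and $A:=\spn(J)$, and let $X$ be the set of tails of $A$. The set $J\cup\{g_1,\ldots,g_k\}$ is a union of
circuits with closure $A$, so $A$ is a cyclic flat. Since $T$ is dependent, $J$ contains a circuit. Hence $A$ is
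non-empty and $|J|\ge\rk(A)+1$.

For $e\in J$, let $U_e$ be the vertex set of the subtree of $T$ rooted at the head of $e$. Call $e$ {\em terminal} if
$U_e\cap X=\emptyset$. For each non-terminal $e\in J$, choose a vertex $x_e\in U_e\cap X$ of minimum depth in $T$. All
arcs of $J$ have their tails in $X$, so $e$ is the last arc of $J$ on the path in $T$ from $r$ to $x_e$. The vertices
$x_e$ are therefore distinct. Each of them has a proper ancestor in $X$, so a vertex of minimum depth in $X$ is not among
them. It follows that at most $|X|-1$ arcs of $J$ are non-terminal. By~\eqref{eq:rank}, the number of terminal arcs is at
least
$$|J|-|X|+1\ \ge\ \rk(A)-t(A)+2\ \ge\ \nu(A)+1.$$

The sets $U_e$ of terminal arcs are pairwise disjoint. Indeed, if $U_e\subsetneq U_{e'}$, then $U_{e'}$ contains the tail
of $e$, which is in $X$. So there is a terminal arc $e$ such that no subset of $U_e$ is guarded by $A$. Let $c$ be the
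head of $e$, and let $Z$ be the set of vertices that can reach $c$ without using an arc of $A$. Every arc entering $Z$
belongs to $A$, and $r\notin U_e$; hence $Z\not\sse U_e$. Thus there is a simple path $R$ to $c$ that avoids $A$, starts
at a vertex $s\notin U_e$, and has all its other vertices in $U_e$.

Let $P$ be the path in $T$ from $r$ to $s$. It avoids $U_e$, so $Q_{k+1}:=PR$ is simple. The only arc of $T$ entering
$U_e$ is $e\in A$, so the first arc of $R$ is not in $T$. Hence $P_{k+1}=P$ and $R_{k+1}=R$. Conditions (a), (b) and (d)
hold by construction. For (c), note that each $P_i$ with $i\le k$ ends at the tail of $g_i\in A$, which lies in $X$. If
$P_i$ met $U_e$, it would end in $U_e$, contrary to $e$ being terminal.

The new signature replaces the final $\infty$ by a finite entry, so it is smaller.
\end{pf}

\begin{cl}\label{cl:advance}
If $k\ge1$ and $Q_k$ is not blocked, then there is a state with a smaller signature.
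\end{cl}

\begin{pf}
Let $g:=g_k=(u,w)$, so that $g\notin\spn(T)$. Let $e$ be the arc of $T$ entering $w$, and put $T':=T-e+g$. The path in
$T$ from $r$ to $u$ is $P_k$, which does not contain $w$. Hence $T'$ is an arborescence, and $\rk(T')=\rk(T-e)+1$. Since
$T$ has maximum rank, we get
\begin{equation}\label{eq:coloop}
e\notin\spn(T-e)\qquad\text{and}\qquad\rk(T')=\rk(T).
\end{equation}
In particular $e\notin J_0$. Let $j$ be the smallest index in $\{1,\ldots,k-1\}$ with $e\in J_j$, and let $j:=k$ if there
is no such index. We show that $(T';Q_1,\ldots,Q_j)$ is a state with a smaller signature.

Consider first any $i<k$. By (c), $w$ is not on $P_i$, so $P_i$ lies in $T'$. Also $g_i\ne g$, because
$g_i\in\spn(T)$. Thus the decomposition $Q_i=P_iR_i$ is the same for $T'$ as for $T$.

Next, let $Y=\emptyset$, or $Y=\{g_i\}$ for some $1\le i<j$. No circuit of $T\cup Y$ contains $e$, since
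$e\notin J_{j-1}$. No circuit of $T'\cup Y$ contains $g$, since $(T-e)\cup Y\sse\spn(T)$. So $T\cup Y$ and $T'\cup Y$
contain the same circuits. Consequently $J_0,\ldots,J_{j-1}$ are unchanged, and $Q_1,\ldots,Q_{j-1}$ remain blocked. The
arcs named in (a) for $i\le j$ lie in $J_{j-1}\sse T'$, so (a) still holds. It remains to examine $Q_j$.

\medskip
Case 1: {\em $j=k$.} The initial segment of $Q_k$ in $T'$ includes $g$, so $R_k$ is replaced by a proper final segment
of itself. This segment is not empty: by (a) and (b), the last arc of $Q_k$ differs from the arc of $T'$ with the same
head. Conditions (b) and (c) are inherited, and $s_k$ drops from $2|R_k|-1$ to at most $2|R_k|-2$.

\medskip
Case 2: {\em $j<k$.} Conditions (b) and (c) are unchanged. We claim that $Q_j$ is no longer blocked. Since
$e\in J_j\setminus J_{j-1}$, the arc $e$ lies in a circuit of $T+g_j$; that is, $e\in\spn(T-e+g_j)$.
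By~\eqref{eq:coloop} this forces $g_j\notin\spn(T-e)$. If we had $g_j\in\spn(T-e+g)$, the exchange property would give
$$g\in\spn(T-e+g_j)\sse\spn(T),$$
which is false. So $g_j\notin\spn(T')$, and $s_j$ drops by one.

\medskip
In both cases $s_1,\ldots,s_{j-1}$ are unchanged, so the signature is smaller.
\end{pf}

\noindent Claims~\ref{cl:extend} and~\ref{cl:advance} cover every state, and Lemma~\ref{lem:key} follows.

\subsection{Degree bounds and matroid constraints}

\begin{pf}{\bf [Theorem~\ref{thm:matroid}]}
Let $U$ be the partition matroid that allows one arc from each $\delta^+(v)$. Its rank function is $t$. Let $M$ be the
union of $N$ and $U$. By the matroid union theorem (see~\cite[Chapter~42]{Sch03}),
$$\rk_M(A)=\min_{B\sse A}\big\{|A\setminus B|+\rk_N(B)+t(B)\big\}.$$
If a minimizer $B$ omits some $e\in A$, then $\rk_M(A-e)<\rk_M(A)$, so $e$ lies in no circuit of $M$ contained in $A$.
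For a cyclic flat $A$ the minimizer is therefore $A$ itself, and
$$\rk_M(A)=\rk_N(A)+t(A)\ge\nu(A)+t(A)-1.$$
By Lemma~\ref{lem:key} some arborescence is independent in $M$, which is the assertion. The last sentence of the
theorem follows from~\eqref{eq:weak}, since $\nu(A)\le x(A)\le\rk_N(A)$.
\end{pf}

\begin{pf}{\bf [Theorem~\ref{thm:one}]}
Let $M$ be the partition matroid that allows $b_v+1$ arcs from each $\delta^+(v)$. A cyclic flat has the form
$A=\bigcup_{v\in X}\delta^+(v)$, where $d^+(v)\ge b_v+2$ for all $v\in X$. For such a set, $t(A)=|X|$ and
$\rk(A)=b(X)+|X|$. Thus~\eqref{eq:rank} follows from $(*)$, and Lemma~\ref{lem:key} applies.
\end{pf}

\begin{pf}{\bf [Corollary~\ref{cor:estimate}]}
The LP can be solved in polynomial time, since its cut constraints are separated by minimum cut computations. Let
$\beta$ be the least integer for which it is feasible with $b_v=\beta$ for all $v$. Then $\beta\le\Delta^*$, and
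Theorem~\ref{thm:one} gives $\Delta^*\le\beta+1$.
\end{pf}

\section{An Almost-Linear Time Algorithm}
\label{sec:fast}

In this section we prove Theorem~\ref{thm:fast}. Run a depth-first search on the reverse of $D$, starting at $r$ and
restarting at unvisited vertices as needed. Let $\desc(v)$ be the set of descendants of $v$ in the resulting forest,
including $v$. If $v$ has parent $\pi(v)$ in this forest, then $(v,\pi(v))$ is an arc of $D$; we call it the {\em return
arc} of $v$. Return arcs lead from every vertex of $\desc(v)$ to $v$.

\begin{definition}
For $v\ne r$, the {\em loop} $L(v)$ is the vertex set of the strong component containing $v$ in the subgraph of $D$
induced on $\desc(v)$. The vertex $v$ is its {\em header}.
\end{definition}

No loop contains $r$. We need two standard properties.

\begin{cl}\label{cl:loops}
(i) The loops form a laminar family of $n-1$ distinct sets, and the header of a loop lies in no smaller loop.
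(ii) If $K\sse V\setminus\{r\}$ induces a strongly connected subgraph and $v$ is the first vertex of $K$ visited by the
search, then $K\sse L(v)$.
\end{cl}

\begin{pf}
Suppose that $L(u)$ and $L(v)$ intersect, with $u\ne v$. Then one of $u,v$ is a descendant of the other, say
$u\in\desc(v)$. The set $L(u)\cup L(v)$ is strongly connected and lies in $\desc(v)$, so $L(u)\sse L(v)$. Moreover
$v\notin\desc(u)$, so $v\notin L(u)$. This proves (i).

For (ii), at the moment $v$ is visited, every other vertex of $K$ can be reached from $v$ in the reverse of $D$ through
unvisited vertices. Hence $K\sse\desc(v)$, and so $K\sse L(v)$.
\end{pf}

The algorithm is as follows.
\begin{enumerate}
\item Compute the search forest and the loops.
\item\label{step:assign} For each $v\ne r$ choose an arc $a_v\in\delta^-(L(v))$, so that each vertex $u$ is the tail of
  $a_v$ for at most $b_u+1$ vertices $v$. If this is impossible, return a set violating $(*)$.
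\item Return the subgraph $H$ formed by the return arcs and the arcs $a_v$.
\end{enumerate}
Each vertex has at most one return arc, so the out-degrees of $H$ are at most $b_v+2$.

\subsection{Correctness}

\begin{lemma}\label{lem:reach}
For any choice of arcs $a_v\in\delta^-(L(v))$, every vertex is reachable from $r$ in $H$. If $D$ is strongly connected,
then so is $H$.
\end{lemma}

\begin{pf}
Suppose that the set $Z$ of vertices not reachable from $r$ in $H$ is non-empty. Let $K$ be a strong component of the
induced subgraph $D[Z]$ that is entered by no arc of $D[Z]$. Let $v$ be the first vertex of $K$ visited by the search.
Every descendant of $v$ reaches $v$ by return arcs, so $L(v)\sse\desc(v)\sse Z$. The set $L(v)$ is strongly connected,
and it contains $K$ by Claim~\ref{cl:loops}. Hence $L(v)=K$. The arc $a_v$ therefore enters $K$, so its tail lies outside
$Z$. But then its head is reachable from $r$ in $H$, a contradiction.

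If $D$ is strongly connected, the search forest is a single tree with root $r$. The return arcs then lead from every
vertex to $r$.
\end{pf}

Step~\ref{step:assign} is a bipartite assignment of loops to tails. For $Y\sse V\setminus\{r\}$, let $\Gamma(Y)$ be the
set of tails of the arcs that enter at least one loop $L(v)$ with $v\in Y$. By Hall's theorem, the step fails only if
some $Y$ satisfies
\begin{equation}\label{eq:hall}
|Y|\ge b(\Gamma(Y))+|\Gamma(Y)|+1.
\end{equation}

\begin{lemma}\label{lem:hall}
If $Y$ satisfies~\eqref{eq:hall}, then $X:=\Gamma(Y)$ violates $(*)$.
\end{lemma}

\begin{pf}
Let $\mathcal{L}:=\{L(v)\mid v\in Y\}\cup\{V\}$, and regard $r$ as the header of $V$. This is a laminar family of
$|Y|+1\ge2$ sets. Within each member, every vertex is reachable from the header.

Consider a member $L$ that is not inclusion-wise minimal. Its header lies in no smaller member. Follow a path inside $L$
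from the header until it first enters a smaller member. The tail of the last arc belongs to $X$, and $L$ is the smallest
member containing this tail. Different non-minimal members thus yield different vertices of $X$. So the number of
minimal members is at least
$$|Y|+1-|X|\ge b(X)+2.$$
The minimal members are pairwise disjoint loops, and every arc entering one of them has its tail in $X$. Hence
$\nu(X)\ge b(X)+2$.
\end{pf}

\subsection{Running time}

We use two known algorithms.
\begin{itemize}
\item Given a digraph and a depth-first search forest, the inclusion forest of the loops can be computed in
  $O(m\log n)$ time, and even in linear time~\cite{Tar76,BGK+08}.
\item An integral maximum flow in a network with $m'$ arcs and polynomially bounded integer capacities can be computed
  in deterministic time $(m')^{1+o(1)}$~\cite{CKL+22,BCK+23}.
\end{itemize}

\begin{pf}{\bf [Theorem~\ref{thm:fast}]}
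By Lemmas~\ref{lem:reach} and~\ref{lem:hall}, it remains to implement Step~\ref{step:assign}. An arc may enter many
loops, so we do not write down the bipartite graph explicitly.

Let $\Lambda$ be the tree on $V$, rooted at $r$, in which the parent of $v$ is the header of the smallest loop properly
containing $L(v)$, or $r$ if there is no such loop. By Claim~\ref{cl:loops}, $L(v)$ is the vertex set of the subtree of
$\Lambda$ at $v$. So an arc $(u,w)$ enters $L(v)$ exactly when $v$ lies on the path of $\Lambda$ from $w$ up to, but
excluding, the lowest common ancestor of $u$ and $w$. Call this path the {\em range} of the arc.

A {\em segment} is an upward path in $\Lambda-r$ whose number of vertices is a power of two. There are $O(n\log n)$
segments. Every non-empty range is the union of two segments, which may overlap or coincide. Build a network with a
source, a sink, a node for each $u\in V$ and a node for each segment, joined as follows.
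\begin{itemize}
\item The source is joined to each $u\in V$, with capacity $\min\{b_u+1,n\}$.
\item For each arc $(u,w)$ with non-empty range, $u$ is joined to two segments whose union is this range, with
  capacity $n$.
\item Each segment with more than one vertex is joined to its two halves, with capacity $n$.
\item Each one-vertex segment is joined to the sink, with capacity one.
\end{itemize}
The network has $O(m+n\log n)$ arcs. It can be built in $O(m\log n)$ time from a table of $2^j$-th ancestors in
$\Lambda$. The node $u$ reaches the segment $\{v\}$ if and only if some arc with tail $u$ enters $L(v)$.

Compute an integral maximum flow. If its value is $n-1$, it decomposes into $n-1$ paths of length $O(\log n)$, and these
specify the arcs $a_v$. Otherwise a minimum cut has capacity less than $n-1$, and so contains no arc of capacity $n$. Let
$Y$ be the set of $v$ whose segment $\{v\}$ is on the sink side of this cut. Then all nodes of $\Gamma(Y)$ are on the sink
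side as well, and
$$\sum_{u\in\Gamma(Y)}(b_u+1)+(n-1-|Y|)<n-1.$$
This is~\eqref{eq:hall}. We find $\Gamma(Y)$ by a backward search in the network and return it.
\end{pf}

\begin{pf}{\bf [Corollary~\ref{cor:fast}]}
Fix the search forest, and find by binary search the least uniform bound for which Step~\ref{step:assign} succeeds. This
bound is at most $\Delta^*$, because $(*)$ holds for $b_v=\Delta^*$. Any arborescence in $H$ gives the first part. Every
strongly connected spanning subgraph contains an arborescence, so $H$ itself gives the second part.

For the third part, replace each edge by two opposite arcs and choose any root $r$. Spanning trees of maximum degree at
most $B$ correspond to arborescences with $b_r=B$ and $b_v=B-1$ for $v\ne r$. Apply the same search to $B\ge1$.
\end{pf}

\section{Integrality Gaps and Highly Connected Digraphs}
\label{sec:gap}

\subsection{Proof of Theorem~\ref{thm:strong}}

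In a $k$-arc-strong digraph, the vector with $x_e=1/k$ for all $e$ is a fractional arborescence for every root. It
satisfies the bounds $b_v=\lceil d^+(v)/k\rceil$, so the first statement follows from Theorem~\ref{thm:one}.

For the second statement we use an idea from the cost lower bound of~\cite{BKN08}: omitting one arc can force a long path
of small fractional value into the solution. Fix $k\ge3$. The digraph $D_k$ has vertices $s$ and $u$, and vertices
$p_i,u_i,v_{ij},y_{ij},z_{ij}$ for $i,j\in\{1,\ldots,k+1\}$. Its arcs are:
\begin{itemize}
\item $k$ copies of each of $(s,u)$, $(s,u_i)$, $(p_i,v_{ij})$, $(v_{ij},y_{ij})$, $(y_{ij},s)$ and $(z_{ij},s)$;
\item $k-1$ copies of each of $(u,p_i)$ and $(u_i,z_{ij})$;
\item one copy of each $(v_{ij},z_{ij})$, and one copy of each arc of the paths
  $W_i:=\langle s,v_{i1},\ldots,v_{i,k+1},p_i\rangle$.
\end{itemize}

\begin{cl}
$D_k$ is $k$-arc-strong.
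\end{cl}

\begin{pf}
Write $a\Rightarrow a'$ if there are $k$ arc-disjoint paths from $a$ to $a'$. By Menger's theorem this relation is
transitive. The bundles of $k$ arcs give $s\Rightarrow u$, $s\Rightarrow u_i$, $z_{ij}\Rightarrow s$, and
$p_i\Rightarrow v_{ij}\Rightarrow y_{ij}\Rightarrow s$. We have $s\Rightarrow p_i$, using $W_i$ and $k-1$ paths through
$u$. Similarly $s\Rightarrow z_{ij}$, using one path along $W_i$ and $k-1$ paths through $u_i$. Finally, $u$ and each $u_i$
have $k^2-1\ge k$ outgoing arcs, all leading to vertices $a$ with $a\Rightarrow s$. So $u\Rightarrow s$ and
$u_i\Rightarrow s$.
\end{pf}

We have $d^+(u)=d^+(u_i)=k^2-1$ and $d^+(v_{ij})=k+2$. Since $k\ge3$, the bound $d^+(v)/k+1$ allows at most $k$ children
for $u$ and for each $u_i$, and at most two children for each $v_{ij}$.

\begin{cl}\label{cl:three}
In any arborescence of $D_k$ rooted at $s$, if $u$ and all the $u_i$ have at most $k$ children each, then some $v_{ij}$ has
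three children.
\end{cl}

\begin{pf}
Some $p_i$ is not a child of $u$, so its parent is $v_{i,k+1}$. The only in-neighbors of $v_{ij}$ are $p_i$ and its
predecessor on $W_i$. An ancestor of $p_i$ cannot be a child of $p_i$, so the path from $s$ to $p_i$ in the arborescence
is $W_i$. Next, some $z_{ij}$ is not a child of $u_i$, so it is a child of $v_{ij}$. Then $v_{ij}$ has three children:
$z_{ij}$, $y_{ij}$, and its successor on $W_i$.
\end{pf}

This refutes the conjectured bound for the root $s$. To cover all roots, glue two copies of $D_k$ at $s$. Any
arborescence of the resulting digraph induces an arborescence rooted at $s$ on one of the two copies, and
Claim~\ref{cl:three} applies to that copy. This proves Theorem~\ref{thm:strong}.

Parallel arcs are not essential. Replace each of the vertices $s,p_i,y_{ij},z_{ij}$ by a complete digraph on $k+1$
vertices, and attach the arcs of each bundle to distinct vertices of it. The result is $k$-arc-strong, and the
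out-degrees of $u,u_i,v_{ij}$ are unchanged. The proof of Claim~\ref{cl:three} still works if we consider a vertex of
minimum depth in each complete digraph.

\subsection{Integrality gaps}

The LP on $D_k$ with root $s$ is feasible for the bounds $b_v=\lceil d^+(v)/k\rceil$. These equal $k$ at $u$ and each
$u_i$, and two at each $v_{ij}$. By Claim~\ref{cl:three} no arborescence meets them. Together with
Theorem~\ref{thm:one}, this shows that the additive integrality gap of the natural LP is exactly one.

For crossing constraints, the error must grow with the number of tails. The example is the path version of the planar
min-cut gap in~\cite{BK+10}. Join $r$ to a vertex $z$ by $q$ internally disjoint paths with arc sets $E_1,\ldots,E_q$,
each of size $q$, and add an arc from $z$ to every internal vertex. Give value $1/q$ to the path arcs and value one to the
others. This is a fractional arborescence with $x(E_i)=1$ for all $i$. However, every arborescence contains a path from
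$r$ to $z$, and hence all of some $E_i$. It exceeds the bound $b_i=1$ by $t(E_i)-1$, while Theorem~\ref{thm:matroid}
guarantees an error of at most $t(E_i)$.

\end{document}
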